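\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\eps{\epsilon}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\bP{\mathbf P}
\def\aP{\overline{\mathbf P}}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\k{\mathsf k}
\def\1{\mathbf 1}
\def\lr{\leftrightarrow}

\title{The rate of exponential decay for the two-dimensional\\ random field Ising model at low temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random field Ising model on $\Z^2$ with independent Gaussian fields of variance $\eps^2$. For every temperature $0\le T<T_c$, we prove that the boundary influence decays exponentially at rate $1/\xi$, where $\xi=e^{\Theta(\eps^{-4/3})}$ as $\eps\downarrow0$. The upper bound on $\xi$ holds with an absolute constant at all temperatures; the best previous bound was $\exp(\exp(O(\eps^{-2})))$. This answers a question of Ding and Wirth. It also extends to the whole low temperature phase the determination of the decay rate obtained at $T_c$ by Ding, Huang and Xia.
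\end{abstract}

\section{Introduction}

Let $\Lambda_N=[-N,N]^2\cap\Z^2$, let $o$ be the origin, and let $(h_x)_{x\in\Z^2}$ be independent standard normal variables, with law $\P$ and expectation $\E$. For a finite $\Omega\subset\Z^2$ and a field $g$, consider the Hamiltonian
\[
H^\pm_{\Omega,g}(\sigma)=-\sum_{x\sim y,\ \{x,y\}\cap\Omega\ne\emptyset}\sigma_x\sigma_y-\sum_{x\in\Omega}g_x\sigma_x
\]
on spin configurations equal to $\pm1$ off $\Omega$. We write $\mu^\pm_{\Omega,g}$, $\langle\cdot\rangle^\pm_{\Omega,g}$ and $\cZ^\pm_{\Omega,g}$ for the Gibbs measure at temperature $T$, its expectation and its partition function. At $T=0$ the measure sits on the ground state. The random field Ising model (RFIM) has $g=\eps h$, and its \textbf{boundary influence} is
\[
m(T,N,\eps)=\E\,\mathbf m(T,N,\eps h),\qquad \mathbf m(T,N,g)=\tfrac12\big(\langle\sigma_o\rangle^+_{\Lambda_N,g}-\langle\sigma_o\rangle^-_{\Lambda_N,g}\big).
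\]
It decays exponentially in $N$ for all $\eps>0$ \cite{DX,AHP}. We study the \textbf{correlation length} $\xi(T,\eps)$ defined by
\[
\xi(T,\eps)^{-1}=\liminf_{N\to\infty}-N^{-1}\log m(T,N,\eps).
\]
Let $T_c$ be the critical temperature without disorder. The main theorem of Ding, Huang and Xia \cite{DHX} gives $\xi(T_c,\eps)=\Theta(\eps^{-8/7})$. For $T<T_c$ they found the scale at which $m$ first drops by a constant factor, and they left the decay rate open. The next two theorems determine it.

\begin{thm}\label{thm:up}
There is an absolute constant $C$ such that for all $T\ge0$, $0<\eps\le1$ and $N\ge1$,
\[
m(T,N,\eps)\le C\exp\big(-Ne^{-C\eps^{-4/3}}\big).
\]
The same bound holds if an arbitrary constant is added to the field $\eps h$.
\end{thm}

\begin{thm}\label{thm:low}
For every $0\le T<T_c$ there are $c,\eps_0>0$ such that for all $0<\eps\le\eps_0$ and $N\ge1$,
\[
m(T,N,\eps)\ge c\exp\big(-Ne^{-c\eps^{-4/3}}\big).
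\]
\end{thm}

Together with \cite{DHX}, these theorems show that, as $\eps\downarrow0$,
\begin{equation}\label{eq:xi}
\xi(T_c,\eps)=\Theta(\eps^{-8/7}),\qquad \xi(T,\eps)=e^{\Theta(\eps^{-4/3})}\quad\text{for every }0\le T<T_c .
\end{equation}
The same holds with $\limsup$ in the definition of $\xi$. For $T>T_c$, $\xi$ stays bounded \cite{ABF,DSS}. Thus the order of $\log\xi$, whenever it diverges, is now known at every fixed temperature.

We do not treat the crossover in which $T\uparrow T_c$ together with $\eps\downarrow0$, and we do not show that $\eps^{4/3}\log\xi$ converges. Theorem~\ref{thm:low} concerns the disorder average only: its proof uses rare fields.

\subsection{Previous works}

Aizenman and Wehr \cite{AW} proved the prediction of Imry and Ma \cite{IM} that $m\to0$. Rates were obtained in \cite{Cha,AP}, and exponential decay in \cite{DX,AHP}. The question of how the correlation length depends on $\eps$ was raised in \cite{AHP}. Bar-Nir \cite{BN} made the proof of exponential decay quantitative and obtained $\xi\le\exp(\exp(C\eps^{-2}))$. To our knowledge this was the best upper bound for $T<T_c$.

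The exponent $4/3$ was discovered by Ding and Wirth \cite{DW} for a different length, namely the first $N$ at which $m$ falls below a fixed threshold. They proved the upper bound $e^{C\eps^{-4/3}}$ for this length at all temperatures, and a matching lower bound at $T=0$. The lower bound was extended to small $T$ in \cite{DZ}, and to all $T<T_c$ in \cite{DHX} by the method of \cite{DLX}. The exponent goes back to a matching theorem of Leighton and Shor \cite{LS}. Continuum versions are studied in \cite{RW,OPW,COP}, and the threshold length of the random-bond Potts model in \cite{SS}.

Bounds on the threshold length do not directly give either bound on $\xi$. Ding and Wirth asked whether $\xi$ has the same scaling \cite[Remark 1.5]{DW}, and \eqref{eq:xi} answers this. We know of no earlier lower bound on $\xi$ for $T<T_c$ that diverges as $\eps\downarrow0$.

\subsection{Proof ingredients}

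For the upper bound we compare $m$ with the surface tension per unit length $\tau$, as in \cite{AP,AHP}. Roughly, $\eps m\lesssim\tau\lesssim m$ at each scale.
\begin{itemize}
\item We localize the polygon construction and monotonicity argument of \cite{DW}. This shows that $m$ halves within $O((\tau/\eps m)^{4/3})$ dyadic scales. On its own it gives only a power law with a small exponent.
\item The main new step is that a decrease of $m$ forces a larger decrease of $\tau$. If $m$ decreases at some scale, then the disagreement percolation has holes of that size, with some probability $p$. When $p$ is small, $m$ loses a fraction $O(p^{7/8})$. A cut steered through the holes saves a fraction of order $p^{3/4}$ of $\tau$, which is much more.
\item When $p$ is not small, $m$ may collapse and we may lose what was gained in the ratio $\tau/m$. But such a scale lengthens disagreement paths by a constant factor at all larger scales. This is a version, for a sparse set of scales, of the tortuosity argument of \cite{AB}, first used for the RFIM in \cite{DX}.
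\end{itemize}
The waiting times between scales of the last kind decrease geometrically, and their sum is $O(\eps^{-4/3})$.

For the lower bound we shift the field by small constants on the blocks of a long strip. The shifts solve a convex minimization problem, and they bring most of the strip to phase coexistence at a small Gaussian cost. At positive temperature we also use the joint flip of spins and fields from \cite{DZ}.

Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:out} derives both theorems from statements that are proved in Sections~\ref{sec:up} and~\ref{sec:low}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}

We write $\beta=1/T$. The set $\Lambda_r(x)$ consists of the lattice points within $\ell^\infty$-distance $r$ of $x$, and $|x-y|$ is the Euclidean distance. For $A\subset\Z^2$, $\partial A$ is its edge boundary, $h_A=\sum_{x\in A}h_x$ and $\hat h_A=h_A/\sqrt{|A|}$. The norm of $L^q(\P)$ is $\|\cdot\|_q$. Constants $c,C>0$ may change from line to line. They are absolute in the proof of Theorem~\ref{thm:up}, and may depend on $T$ in the proof of Theorem~\ref{thm:low}.

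\subsection{Disagreement percolation and surface tension}

Let $T>0$. We suppress the field from the notation and set
\[
D_\Omega(x)=\tfrac12\big(\langle\sigma_x\rangle^+_\Omega-\langle\sigma_x\rangle^-_\Omega\big),\quad D_r(x)=D_{\Lambda_r(x)}(x),\quad m(r)=\E D_r(o),\quad G(\Omega)=\tfrac T2\log\frac{\cZ^+_\Omega}{\cZ^-_\Omega}.
\]
Then $D_\Omega(x)\ge0$ is decreasing in $\Omega$, and $\partial G(\Omega)/\partial h_x=\eps D_\Omega(x)$ for $x\in\Omega$. Let $A\subset\Omega$ have no neighbour in $\Omega^c$, and let $G^\pm(A,\Omega)$ be the limit of $G(\Omega)$ as the field on $A$ tends to $\pm\infty$. These limits depend only on the field in $\Omega\setminus A$, and
\begin{equation}\label{eq:sandwich}
G^-(A,\Omega)\le G(\Omega)\le G^+(A,\Omega).
\end{equation}
The \textbf{surface tension} is $\cT(A,\Omega)=G^+(A,\Omega)-G^-(A,\Omega)$. We put
\[
\cT_R=\cT(\Lambda_R,\Lambda_{2R}),\qquad \tau(R)=\E\cT_R/R .
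\]

We use the disagreement percolation of \cite{AHP} in the following form. Sample independently $\sigma\sim\mu^+_\Omega$, $\sigma'\sim\mu^-_\Omega$, and Bernoulli variables $U_e$ with mean $1-e^{-4\beta}$. An edge $e$ is \textbf{open} if $U_e=1$ and $(\sigma,\sigma')=(1,-1)$ at both of its endpoints. Let $\bP_\Omega$ be the resulting law for a fixed field, and let $\aP_\Omega=\E\bP_\Omega$. Connection by an open path is denoted by $\lr$. An edge is \emph{in} $\Omega$ if it has an endpoint in $\Omega$. A \textbf{dual path in} $\Omega$ is a path of the dual lattice that crosses only closed edges in $\Omega$.

The following facts are essentially from \cite{AHP} and \cite[Section 2]{DHX}.

\begin{lem}\label{lem:basic}
\begin{enumerate}[(i)]
\item (FKG) Increasing events are positively correlated under $\bP_\Omega$, and so are decreasing events.
\item (CBC) Let $\Omega_1,\dots,\Omega_n\subset\Omega$, with no edge in two of them. If $\cA_i$ is increasing and depends on the edges in $\Omega_i$, then $\bP_\Omega(\bigcap_i\cA_i)\le\prod_i\bP_{\Omega_i}(\cA_i)$. The same holds for $\aP$.
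\item $D_\Omega(x)=\bP_\Omega(x\lr\Omega^c)$ and $\cT(A,\Omega)=-\frac T2\log\bP_{\Omega\setminus A}(A\not\lr\Omega^c)$.
\item $\bP_\Omega(x\lr y)\ge\frac14\mathrm{Cov}_{\mu^+_\Omega}(\sigma_x,\sigma_y)$.
\end{enumerate}
\end{lem}

\begin{proof}
The open edges form an increasing function of $(\sigma,-\sigma',U)$. So (i) and (ii) follow from the FKG inequality, the Markov property and boundary monotonicity for the spins.

Given $\sigma+\sigma'$, the spins $(\sigma-\sigma')/2$ on $\{\sigma\ne\sigma'\}$ form a zero-field Ising model at inverse temperature $2\beta$. The open clusters are the plus clusters of its Edwards--Sokal coupling. Clusters containing no fixed spin have symmetric signs, which gives the formula for $D_\Omega$. Reversing the clusters that meet $A$ gives
\[
\bP_{\Omega\setminus A}(A\not\lr\Omega^c)=\frac{\cZ^{+-}\cZ^{-+}}{\cZ^{++}\cZ^{--}}=e^{-2\beta\cT(A,\Omega)},
\]
where the superscripts are the boundary values on $A$ and on $\Omega^c$. Finally, if $\sigma'$ is also sampled from $\mu^+_\Omega$, the same representation gives equality in (iv). This change can only decrease the connection probability.
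\end{proof}

By (ii), a decreasing event becomes more likely when the domain is enlarged.

\subsection{Lattice animals}

An \emph{animal} is a subset of $\Z^2$ that is connected when points at $\ell^\infty$-distance at most $2$ are joined. At most $C^n$ animals of size $n$ contain a given point. A random marking of $\Z^2$ is \emph{$q$-sparse} if any $j$ points at mutual $\ell^\infty$-distances at least $10$ are all marked with probability at most $q^j$. Then any $j$ distinct points are all marked with probability at most $q^{j/100}$, and a union bound gives the following.

\begin{lem}\label{lem:animal}
For every $\delta>0$ there is $q_0(\delta)>0$ with the following property. For a $q_0(\delta)$-sparse marking, the probability that some animal of size at least $n$ through a given point has a proportion at least $\delta$ of marked points is at most $e^{-10n}$.
\end{lem}

We also use the greedy lattice animal bound of \cite[Proposition 2.2]{DW}, which is based on \cite{LS,Tal}: for $n\ge2$ and $y>0$,
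\begin{equation}\label{eq:greedy}
\P\Big(\max_{\emptyset\ne A\subset\Lambda_n}\frac{|h_A|}{|\partial A|}>C(\log n)^{3/4}+y\Big)\le2e^{-y^2/2}.
\end{equation}
It is stated there for simply connected sets. The general case follows by splitting $A$ into components and filling their holes, as explained there.

\section{Outline of the proof}\label{sec:out}

\subsection{Proof of Theorem~\ref{thm:up}}

Ground states are almost surely unique, so the case $T=0$ follows by letting $T\downarrow0$ at fixed $N$. Assume $T>0$. The argument never uses spin-flip symmetry of the field, so it also covers an added constant.

Fix a large absolute constant $K$, divisible by $10^6$. For a \emph{scale} $k\ge0$ put
\[
\ell_k=K^k,\quad m_k=m(\ell_k),\quad Q_k=[0,\ell_k)^2\cap\Z^2,\quad Y_k=\Big\|\frac1{|Q_k|}\sum_{x\in Q_k}D_{\ell_k}(x)\Big\|_8 .
\]
Call $k$ \textbf{regular} if $Y_k\le K^2m_k$. Let $\Omega_k=\Lambda_{K^2\ell_k}$. Let $\mathtt{Hole}_k$ be the event that some dual path in $\Omega_k$ has endpoints at distance at least $\ell_k/4$, and put
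\[
p_k=\aP_{\Omega_k}(\mathtt{Hole}_k).
\]
Call $k\ge1$ \textbf{solid} if $p_k\le p_*$, and \textbf{porous} otherwise. Here $p_*$ is a small absolute constant, chosen after $K$ so that Lemma~\ref{lem:mass} and Proposition~\ref{prop:solid} hold.

\begin{lem}\label{lem:mass}
\begin{enumerate}[(i)]
\item If $m_n>\ell_n^{-5/4}$, then at least $n/6$ of the scales in $[0,n)$ are regular.
\item If $k$ is regular and solid, then $\log(m_k/m_{k+1})\le2K^2p_k^{7/8}\le\log2$, and $k+1$ is regular.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:porous}
Suppose that at least $j$ scales in $[1,k]$ are porous. Then for $R\ge C\ell_k$ and $\ell_i\le R/4$,
\[
\tau(R)\le Ce^{-cj}m(R/4)+Ce^{-cR/\ell_k},\qquad \|\cT_R\|_2/R\le Ce^{-cj}Y_i+Ce^{-cR/\ell_k}.
\]
\end{prop}

\begin{prop}\label{prop:solid}
Suppose that all scales in $[a,b]$ are regular and solid, and let $R=4\ell_a$. Then for $a+2\le k\le b$,
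\[
\tau(\ell_k)\le C(m_k/m_a)^2\,\|\cT_R\|_2/R .
\]
\end{prop}

\begin{prop}\label{prop:AW}
\begin{enumerate}[(i)]
\item For every integer $R\ge1$, $\eps\,m(3R)\le\tau(R)$.
\item There is an absolute constant $n_0$ such that, if $k$ is regular, $n\ge n_0$ and $m_{k+n}\ge m_k/2$, then $\eps\,m_k\,n^{3/4}\le C\tau(\ell_k)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
Let $n=\lceil C_1\eps^{-4/3}\rceil$, where $C_1$ is large. No other constant below depends on $C_1$. We claim that
\begin{equation}\label{eq:goal}
m_k\le\ell_k^{-5/4}\quad\text{for }k=n\text{ or }k=3n .
\end{equation}
Suppose $m_n>\ell_n^{-5/4}$.

Let $[k_0,b]\subset[1,n)$ be a maximal interval of regular solid scales, and let $j$ be the number of porous scales before it. We first show that
\begin{equation}\label{eq:length}
b-k_0+1\le Ce^{-cj}\eps^{-4/3}+C\log n .
\end{equation}
Take $a=k_0+\lceil C\log n\rceil$ and $R=4\ell_a$; we may assume $a+2\le b$. Since $m_a\ge K^{-2n}$ and $j\le n$, the error term in Proposition~\ref{prop:porous} is negligible, and $\|\cT_R\|_2/R\le Ce^{-cj}m_a$. Proposition~\ref{prop:solid} now gives
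\[
\tau(\ell_k)\le Ce^{-cj}m_k^2/m_a\qquad(a+2\le k\le b).
\]
Let $I_i$ be the interval of those $k\in[a+2,b]$ with $2^{-i-1}<m_k/m_a\le2^{-i}$. By Proposition~\ref{prop:AW}(ii),
\[
|I_i|\le n_0+C(2^ie^{cj}\eps)^{-4/3}.
\]
Also $\eps m_k/2\le\eps m_{k+1}\le\tau(\ell_k)$ by Proposition~\ref{prop:AW}(i), so $I_i$ is empty unless $2^i\le C/\eps\le Cn$. Summing over $i$ proves \eqref{eq:length}.

By Lemma~\ref{lem:mass}(ii), such an interval ends only when $b+1$ is porous or equals $n$. So different intervals have different values of $j$. If $J$ is the number of porous scales in $[1,n)$, then Lemma~\ref{lem:mass}(i) and \eqref{eq:length} give
\[
n/6-1\le J+C\eps^{-4/3}+C(J+1)\log n .
\]
For large $C_1$ this forces $J\ge cn/\log n$. Apply Propositions~\ref{prop:AW}(i) and~\ref{prop:porous} with $R=4\ell_k$, where $k\ge2n$. As $1/\eps\le n$, we get
\[
m_{k+1}\le Cne^{-cJ}m_k+Cn\exp(-cK^{k-n})\le K^{-10}m_k+K^{-10n}.
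\]
Hence $m_{3n}\le3K^{-10n}$, which proves \eqref{eq:goal}.

Let $\ell=\ell_k$ be given by \eqref{eq:goal}. Mark $z$ if $\Lambda_\ell(\ell z)\lr\Lambda_{3\ell}(\ell z)^c$. Such a connection passes through one of the $16\ell$ points at $\ell^\infty$-distance $2\ell$ from $\ell z$. By CBC, the marking is $16\ell^{-1/4}$-sparse under $\aP_{\Lambda_N}$ on the points with $\Lambda_{4\ell}(\ell z)\subset\Lambda_N$. If $N\ge20\ell$ and $o\lr\Lambda_N^c$, then at least $N/(10\ell)$ such points form a marked animal through $o$. Lemma~\ref{lem:animal} gives $m(N)\le Ce^{-N/\ell}$ for all $N$, and $\ell\le K^{3n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:low}}

For a small constant $c_1>0$ put
\begin{equation}\label{eq:ksw}
\k=\lfloor e^{c_1\eps^{-4/3}}\rfloor,\qquad s=\k^2,\qquad w=\k^3 .
\end{equation}

\begin{prop}\label{prop:tune}
Fix $0\le T<T_c$. The following holds if $c_1$, and then $\eps$, are small enough. For every $N\ge w^2$ with $w\mid N+1$, there is a deterministic finite set $\mathcal S$ of fields on $\Lambda_N$ such that
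\[
\log|\mathcal S|\le C\frac{N\log\k}{\k},\qquad \max_{t\in\mathcal S}\sum_xt_x^2\le C\frac N\k,\qquad
\P\Big(\max_{t\in\mathcal S}\mathbf m(T,N,\eps h+t)\ge e^{-CN/\k}\Big)\ge e^{-CN/\k}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
For $N$ as in the proposition, some $t\in\mathcal S$ satisfies
\[
\E\,\mathbf m(T,N,\eps h+t)\ge e^{-CN\log\k/\k}.
\]
Since $0\le\mathbf m\le1$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\E\,\mathbf m(T,N,\eps h+t)\le m(T,N,\eps)^{1/2}\exp\Big(\frac1{2\eps^2}\sum_xt_x^2\Big).
\]
Thus $m(T,N,\eps)\ge\exp(-CN(\log\k+\eps^{-2})/\k)$. By monotonicity in $N$, we get $m(T,N,\eps)\ge\exp(-N/\sqrt\k)$ for all $N\ge w^2$.

By \cite[Theorem 1.1]{DW} for $T=0$ and \cite[Theorem 1.3]{DHX} for $T>0$, we have $m(T,N,\eps)\ge c$ for $N\le e^{c\eps^{-4/3}}$. This covers $N\le w^2$ when $c_1$ is small.
\end{proof}

\section{Proof ingredients of Theorem~\ref{thm:up}}\label{sec:up}

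\subsection{Proof of Lemma~\ref{lem:mass}}

Rosenthal's inequality \cite{Ros} states that $\|X_1+\dots+X_n\|_8\le C(n\E X_1+n^{1/8}\|X_1\|_8)$ for i.i.d.\ nonnegative variables. Divide $Q_{k+1}$ into $K^2$ translates of $Q_k$. The averages of $D_{\ell_k}$ over these translates fall into nine i.i.d.\ families. Since $D_{\ell_{k+1}}\le D_{\ell_k}$,
\begin{equation}\label{eq:ros}
Y_{k+1}\le\min\big\{Y_k,\ C_0(m_k+K^{-7/4}Y_k)\big\},
\end{equation}
where $C_0$ does not depend on $K$. Choose $K^{1/4}\ge2C_0$. If $k$ is not regular, then $Y_{k+1}\le K^{-3/2}Y_k$. As $m_n\le Y_n$ and $Y_0\le1$, (i) follows.

For (ii), let $x\in Q_k$. Off $\mathtt{Hole}_k$, planar duality gives an open circuit around $x$ in $\Lambda_{\ell_k}(x)$ that is connected to $\Omega_k^c$. Condition on the outermost open circuit around $x$ in that box and on the configuration outside it. Inside it we have the plus/minus boundary condition on a subset of $\Lambda_{\ell_k}(x)$. Therefore
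\[
D_{\ell_{k+1}}(x)\ge D_{\Omega_k}(x)\ge\big(1-\bP_{\Omega_k}(\mathtt{Hole}_k)\big)D_{\ell_k}(x).
\]
Averaging over $x$ and using H\"older's inequality, we get $m_k-m_{k+1}\le Y_kp_k^{7/8}\le K^2p_k^{7/8}m_k$. For small $p_*$ this gives the stated bound. Finally, \eqref{eq:ros} gives $Y_{k+1}\le K^{1/2}m_k\le K^2m_{k+1}$. \qed

\medskip
We shall need holes in a prescribed position. Let $\zeta=10^{-4}$. A \textbf{slit} from $u$ to $v$ at scale $k$ is a dual path in $\Omega_k$ from $u+[-\zeta\ell_k,\zeta\ell_k]^2$ to $v+[-\zeta\ell_k,\zeta\ell_k]^2$. On $\mathtt{Hole}_k$ there is a slit for one of boundedly many pairs $u,v\in\zeta\ell_k\Z^2$ with $\ell_k/5\le|u-v|\le\ell_k/3$. Using rotations by $\pi/2$, we see that for every unit vector $e$ there is such a pair with
\begin{equation}\label{eq:slit}
(v-u)\cdot e\ge\ell_k/8,\qquad \aP_{\Omega_k}(\text{there is a slit from $u$ to $v$})\ge cp_k .
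\end{equation}

\subsection{Proof of Proposition~\ref{prop:porous}}

An open path is \emph{$(R,\lambda)$-short} if its endpoints are at distance at least $R$ and it has fewer than $\lambda R$ edges. We may always stop it when it first reaches distance $R$ from its start. Let $\mathrm H(s,\lambda)$ be the statement
\[
\aP_{\Lambda_{4R}}\big(\text{an $(R,\lambda)$-short path starts in }\Lambda_R\big)\le e^{-R/s}\qquad\text{for all }R\ge s .
\]
Clearly $\mathrm H(1,1)$ holds.

\begin{lem}\label{lem:tort}
There are absolute constants $\alpha,C_*>0$ such that the following holds. If $\mathrm H(s,\lambda)$ holds with $s\ge1$, $k$ is porous and $\ell_k\ge C_*s$, then $\mathrm H(C_*\ell_k,(1+\alpha)\lambda)$ holds.
\end{lem}

\begin{proof}
Let $r=\ell_k$ and $\rho=Mr$. We choose the integer $M$ large, and then $C_*\ge M^6$ large. A \emph{step} is an open path stopped when it first reaches distance $\rho$ from its start. We attach it to a point $z\in\rho\Z^2$ nearest to its start.

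Call $z$ \emph{straight} if some step attached to $z$ stays within distance $r/100$ of the segment joining its endpoints. Call $z$ \emph{fast} if an $(r/M^3,\lambda)$-short path starts in $\Lambda_{2\rho}(z)$. Both events are increasing and depend on the edges in $\Lambda_{4\rho}(z)$.

A step witnessing straightness runs from end to end of one of $CM^4$ deterministic tubes of half-width $r/50$. Take \eqref{eq:slit} with $e$ normal to such a tube. Along the middle third of the tube we can place $cM$ separated translates of $\Omega_k$, so that a slit in any one of them cuts the tube. By CBC, $z$ is straight with $\aP_{\Lambda_{4\rho}(z)}$-probability at most $CM^4(1-cp_*)^{cM}$. By hypothesis, it is fast with probability at most $CM^8e^{-C_*/M^3}$. Our choice of $M$ and $C_*$ makes these at most $q_0(1/100)$ and $q_0(M^{-3})$ respectively.

Suppose $z$ is not fast, and consider a subpath of a step attached to $z$, with endpoints at distance $d$. Cutting it into pieces of displacement between $r/M^3$ and $r/M^3+1$ shows that it has at least $\lambda(d-4\rho M^{-3})$ edges. So the step has at least $\lambda\rho(1-4M^{-3})$ edges. If $z$ is not straight either, split the step at a point at distance more than $r/100$ from its chord. The two displacements add up to at least $\rho(1+c_0M^{-2})$, with $c_0$ absolute. So the step has at least $\lambda\rho(1+c_0M^{-2}-8M^{-3})$ edges.

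Now let $R\ge C_*r$ and $n=\lfloor R/(\rho+1)\rfloor\ge M^3$. Take an open path from $x_0\in\Lambda_R$, stopped at distance $R$, and cut it into consecutive steps, discarding the remainder. For each $0\le i\le n-2$, select a step whose start $x$ satisfies $i\le|x-x_0|/(\rho+1)<i+1$. At most three selected steps are attached to any one point. The points to which the steps are attached form an animal $\mathcal B$ of $\rho\Z^2$, of size at least $(n-1)/3$.

By Lemma~\ref{lem:animal}, outside an event of probability $Cn^2e^{-3n}\le e^{-R/(C_*r)}$, every such animal has a proportion at most $1/100$ of straight points and at most $M^{-3}$ of fast points. If $|\mathcal B|\ge3n$, the path then has at least $2\lambda R$ edges. Otherwise, at most $9n/100$ selected steps are attached to straight points, and at most $9M^{-3}n$ to fast points. The path then has at least
\[
\lambda\rho n\big(1+\tfrac12c_0M^{-2}-CM^{-3}\big)\ge\lambda R\big(1+\tfrac14c_0M^{-2}\big)
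\]
edges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:porous}]
Apply Lemma~\ref{lem:tort} along a sufficiently spaced subsequence of the porous scales. This gives $\mathrm H(C_*\ell_k,\lambda)$ for some $\lambda\ge\max\{1,ce^{cj}\}$. We convert this into a bound on $\cT_R$ by an exploration, as in \cite{AHP}.

Work under $\bP=\bP_{\Lambda_{2R}\setminus\Lambda_R}$, with expectation $\mathbf E$. Let $Z=\Lambda_{5R/3}\setminus\Lambda_{4R/3}$, and let $\Sigma$ be the set of its points with a neighbour outside $\Lambda_{5R/3}$. Let $t(x)$ be the least number of points of $Z$ on an open path from $\Lambda_R$ to $x$ that avoids $\Sigma$ before its last point. For $1\le l\le\lambda R/20$ put
\[
V_l=\{x\notin\Sigma:t(x)<l\},\qquad S_l=\{x\in Z:t(x)=l\}\cup\{x\in\Sigma:t(x)\le l\}.
\]
These sets can be found by revealing only edges that meet $V_l$, and every open edge leaving $V_l$ ends in $S_l$. At most $4|S_l|$ edges meet $S_l$ but not $V_l$. Their variables $U_e$ are independent of the exploration. If they all vanish, then $\Lambda_R\not\lr\Lambda_{2R}^c$. Hence $e^{-2\beta\cT_R}\ge\mathbf Ee^{-16\beta|S_l|}$, and Jensen's inequality gives $\cT_R\le8\mathbf E|S_l|$.

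Average over $l$. The sets $\{x\in Z:t(x)=l\}$ are disjoint, and each of their points is connected to $\Lambda_R$. The second part of $S_l$ is empty unless an $(R/20,\lambda)$-short path starts in $Z$. Therefore
\[
\cT_R\le\frac C{\lambda R}\sum_{x\in Z}D_{R/4}(x)+CR\,\bP\big(\text{an $(R/20,\lambda)$-short path starts in }Z\big).
\]
The last probability has mean at most $Ce^{-cR/\ell_k}$. Taking expectations gives the first bound. For the second, use $D_{R/4}\le D_{\ell_i}$, cover $Z$ by $CR^2/\ell_i^2$ translates of $Q_i$, and take $L^2$ norms.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:solid}}

Recall that $R=4\ell_a$. We build a first passage metric out of dual paths.

A \emph{ring} at $x\in\mathbb R^2$ is a dual circuit in $\Lambda_{2R}(\lfloor x\rfloor)\setminus\Lambda_R(\lfloor x\rfloor)$ that surrounds the inner box. Let $|x-y|\ge r\ge100R$, and let $\Omega_r(x,y)$ be the set of lattice points within distance $r$ of the segment $[x,y]$. A \emph{link} consists of a ring at $x$, a ring at $y$, and a dual path in $\Omega_r(x,y)$ joining them. Define
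\[
d_r(x,y)=-\tfrac T2\log\bP_{\Omega_r(x,y)}(\text{there is a link}),\qquad \nu(r)=\sup_{|x-y|\ge r}\frac{\|d_r(x,y)\|_2}{|x-y|}.
\]
By CBC, $\nu$ is nonincreasing.

Two links with a common endpoint intersect. Indeed, either their rings there meet, or the link with the inner ring crosses the outer ring. So FKG and CBC allow us to concatenate links and add their costs. For a segment $\mathsf s$ of length $|\mathsf s|\ge r$, cut it into equal pieces of length in $[r,2r]$, and let $X_r(\mathsf s)$ be the sum of $d_r$ over the pieces. Each term is independent of all but boundedly many others, so
\begin{equation}\label{eq:X}
\E X_r(\mathsf s)\le\nu(r)|\mathsf s|,\qquad \mathrm{Var}\,X_r(\mathsf s)\le C\nu(r)^2r|\mathsf s| .
\end{equation}

We record three bounds:
\begin{equation}\label{eq:nu}
\nu(\ell_{a+1})\le C\|\cT_R\|_2/R,\qquad \tau(Kr)\le12\nu(r),\qquad r\nu(r)\ge T/2\quad(\ell_{a+1}\le r\le\ell_b).
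\end{equation}
For the first, choose lattice points along $[x,y]$ at consecutive $\ell^\infty$-distances in $[1.2R,1.8R]$. Rings at consecutive points intersect, since their interiors meet and neither can enclose the other. By Lemma~\ref{lem:basic}(iii), each ring costs a translate of $\cT_R$. For the second, links along the four sides of $[-3Kr/2,3Kr/2]^2$ separate $\Lambda_{Kr}$ from $\Lambda_{2Kr}^c$. For the third, let $\ell_i\le r<\ell_{i+1}$ and $y=(r,0)$. A link from $o$ to $y$ implies $\mathtt{Hole}_i$. Hence $\E e^{-2\beta d_r(o,y)}\le p_i\le1/e$, and Jensen's inequality applies.

The next lemma is the main gain.

\begin{lem}\label{lem:gain}
Let $k\le b$, $s=\ell_k$ and $p=p_k$, and suppose $sp^2\ge\ell_{a+1}$. If $p_*$ is small enough, then
\[
\nu(sp^{-3})\le\big(1-p^{3/4}/100\big)\,\nu(sp^2).
\]
\end{lem}

\begin{proof}
Put $r=sp^2$, $\nu=\nu(r)$ and $L=sp^{-3/4}$. Suppose first that $L\le|x-y|\le2L$. Let $e$ be the direction of $y-x$, and take $u,v$ from \eqref{eq:slit}. Place disjoint translates $\Omega_k+z_i$, $1\le i\le n$, with $n$ of order $p^{-13/12}$, in the rectangle
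\[
\{x+t_1e+t_2e^\perp:\ L/3\le t_1\le2L/3,\ |t_2|\le sp^{-1/3}\}.
\]
Let $\Pi_i$ be the $\bP_{\Omega_k+z_i}$-probability of a slit from $u_i=u+z_i$ to $v_i=v+z_i$. The $\Pi_i$ are independent, lie in $[0,1]$, and have mean at least $cp$. So each exceeds $cp/2$ with probability at least $cp/2$. Let $I$ be the first index for which this happens, and put $I=0$ if there is none. For small $p_*$ we have $\P(I\ge1)\ge1/2$.

Let $\mathcal P_0=\{[x,y]\}$. For $i\ge1$, let $\mathcal P_i$ consist of the sides of the two squares of side $4\zeta s$ centred at $u_i$ and $v_i$, a segment from $x$ to a corner of the first square, and a segment from a corner of the second square to $y$. The sideways displacement adds a length of at most $C(sp^{-1/3})^2/L=Csp^{1/12}$. So the total length satisfies
\[
|\mathcal P_i|\le|x-y|-s/8+40\zeta s+Csp^{1/12}\le|x-y|-s/10\qquad(i\ge1).
\]

Since $r$ is much smaller than $\zeta s$, links along the two squares enclose the two end boxes of the slit. The slit therefore joins them. Together with links along the other two segments, this produces a link from $x$ to $y$. Writing $X_r(\mathcal P_i)$ for the sum of $X_r$ over the segments of $\mathcal P_i$, FKG and CBC give
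\[
d_L(x,y)\le X_r(\mathcal P_I)+\tfrac T2\log\frac2{cp}.
\]
By \eqref{eq:nu}, the last term is at most $\nu r\log(2/cp)\le\nu sp$.

The index $I$ depends on the field, but \eqref{eq:X} controls all the choices at once:
\[
\E X_r(\mathcal P_I)\le\nu\,\E|\mathcal P_I|+\Big(\sum_{i=0}^n\mathrm{Var}\,X_r(\mathcal P_i)\Big)^{1/2}\le\nu\big(|x-y|-s/20\big)+C\nu\sqrt{nrL}.
\]
Here $\sqrt{nrL}\le Csp^{1/12}$. It follows that
\[
\E d_L(x,y)\le\nu\big(|x-y|-s/25\big)\le\nu|x-y|\big(1-p^{3/4}/50\big).
\]

Finally let $|x-y|\ge sp^{-3}$. Then $d_{sp^{-3}}(x,y)\le X_L([x,y])$. The mean of the right side is at most $\nu|x-y|(1-p^{3/4}/50)$. By \eqref{eq:X}, its standard deviation is at most $C\nu|x-y|p^{9/8}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solid}]
Write $\nu_i=\nu(\ell_i)$ and $\delta_i=\log(\nu_i/\nu_{i+1})\ge0$. Fix $k'\in[a+1,b)$. For $a+1\le k<k'$ let $n_k=\lceil3\log_K(1/p_k)\rceil$, so that
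\[
p_k^{1/8}\le Cp_*^{1/16}K^{-n_k/48}.
\]
If $[k-n_k,k+n_k]\subset[a+1,k']$, then Lemma~\ref{lem:gain} gives $p_k^{3/4}\le100\sum_{i=k-n_k}^{k+n_k-1}\delta_i$. By Lemma~\ref{lem:mass}(ii),
\[
\log\frac{m_k}{m_{k+1}}\le Cp_k^{7/8}\le Cp_*^{1/16}\sum_{i=a+1}^{k'-1}K^{-|i-k|/48}\delta_i .
\]
Otherwise $n_k>\min\{k-a-1,k'-k\}$, and $\log(m_k/m_{k+1})\le Cp_*^{1/16}K^{-\min\{k-a-1,\,k'-k\}/48}$.

Sum over $k$. For small $p_*$ we obtain
\[
\log\frac{m_{a+1}}{m_{k'}}\le\frac12\Big(1+\log\frac{\nu_{a+1}}{\nu_{k'}}\Big),\qquad\text{that is,}\qquad \nu_{k'}\le e\,\nu_{a+1}\Big(\frac{m_{k'}}{m_{a+1}}\Big)^2 .
\]
Now use $\tau(\ell_{k'+1})\le12\nu_{k'}$, the first bound in \eqref{eq:nu}, and the inequalities $m_{k'}\le2m_{k'+1}$ and $m_a\le2m_{a+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:AW}}

Part (i) is the argument of \cite{AW,AP}. Gaussian integration by parts gives
\[
\E[\hat h_{\Lambda_R}G(\Lambda_{2R})]=\eps|\Lambda_R|^{-1/2}\sum_{x\in\Lambda_R}\E D_{\Lambda_{2R}}(x)\ge\eps R\,m(3R).
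\]
By \eqref{eq:sandwich}, the left side is at most $\E|\hat h_{\Lambda_R}|\cdot\E\cT_R\le\E\cT_R$.

For (ii) we adapt the construction of \cite{DW}. The difference is that the boundary of the resulting region is charged at the rate $\tau(\ell_k)$, rather than at the bare coupling.

\medskip\noindent\textbf{Step 1: the random region.}
Put $r=\ell_k$, $N=\ell_{k+n-1}$ and $\theta=n^{-1/2}$. Let $L_j=NK^{-j}$ for $0\le j<n/2$. For large $n_0$ we have $\theta L_j\ge10^3nr$. For a function $f$ on $[0,N]$ let
\[
W(f)=\{x\in\Z^2:\ 0\le x_1\le N,\ f(x_1)<x_2\le3N\}.
\]
Start with $f=0$. For $j=0,1,\dots$ in turn, go through the $K^j$ intervals $I$ of length $L_j$ that partition $[0,N]$. Let $\phi_I$ be the tent function on $I$ of height $\theta L_j$. The current $f$ is affine on $I$. The \emph{core} $\mathsf C$ of $I$ is the union of the squares $z+Q_k$, $z\in r\Z^2$, that are contained in
\[
\{x:\ x_1\text{ lies in the middle half of }I,\ \ \theta L_j/8\le x_2-f(x_1)\le\theta L_j/4\}.
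\]
If $h_{\mathsf C}>0$, we accept the core and replace $f$ by $f+\phi_I$. Otherwise we reject it and leave $f$ unchanged.

Throughout, $0\le f\le2N$ and $|f'|\le2\sqrt n$. In particular $|\mathsf C|\ge c\theta L_j^2$. The functions $\phi_I'$ are orthogonal, so $\int(f')^2\le4N$, and the graph of $f$ has length at most $3N$.

Later levels raise $f$ by at most $\theta L_j/(K-1)$. Hence the cores are disjoint. An accepted core lies outside all later regions. A rejected core lies inside all later regions, including the proposed ones, at $\ell^\infty$-distance more than $10r$ from their complements. Given the past decisions, the field has its original law, conditioned only on the signs of its sums over the past cores.

\medskip\noindent\textbf{Step 2: the gain.}
For deterministic $W$ put $\widetilde G(W)=G(W)-\E G(W)$; this centring also appears in \cite{SS}. Condition on the past, and let $W=W(f)$ and $W'=W(f+\phi_I)$. The decision at $I$ decreases $\widetilde G$ by
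\[
\big(\widetilde G(W)-\widetilde G(W')\big)\1_{\{h_{\mathsf C}>0\}} .
\]
This does not depend on the field in the accepted cores. It is decreasing in the field in the rejected cores, because $D_W\le D_{W'}$ on $W'$. Conditioning a core on a negative sum decreases its field stochastically. So the conditional mean of the decrement is at least its mean under $\P$ with $W$, $W'$ and $\mathsf C$ held fixed.

Under $\P$, $\widetilde G(W')$ is centred and independent of $h_{\mathsf C}$. Integrating by parts, that mean equals
\[
\tfrac12\E\big[G(W)\,\mathrm{sgn}\,h_{\mathsf C}\big]=\frac\eps{2\sqrt{|\mathsf C|}}\,\E\Big[\psi(\hat h_{\mathsf C})\sum_{x\in\mathsf C}D_W(x)\Big],\qquad \psi(y)=e^{y^2/2}\int_{|y|}^\infty e^{-t^2/2}dt .
\]
Let $X$ be the average of $D_{\ell_{k+n}}(x)\le D_W(x)$ over $\mathsf C$. Then $\E X\ge m_k/2$ and $\|X\|_2\le Y_k\le K^2m_k$. Hence $\E[X;|\hat h_{\mathsf C}|\le C]\ge m_k/4$ for a large absolute $C$. The mean decrement is therefore at least $c\eps m_k\sqrt\theta L_j$. Summing over all intervals, the final region $W_*$ satisfies
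\begin{equation}\label{eq:gainG}
-\E\widetilde G(W_*)\ge c\eps m_k\,n\sqrt\theta\,N=c\eps m_k\,n^{3/4}N .
\end{equation}

\medskip\noindent\textbf{Step 3: the cost.}
Condition on all decisions, which fixes $W_*=W$. Let $A$ be the set of points at $\ell^\infty$-distance more than $10r$ from $W^c$. The set $W\setminus A$ meets no core, so the field on it has its original law. By \eqref{eq:sandwich}, the conditional mean of $-\widetilde G(W)$ is at most $\E\cT(A,W)$, computed for these deterministic sets.

Cover the points at $\ell^\infty$-distance exactly $5r$ from $W^c$ by $CN/r$ boxes $\Lambda_r(z)$ with $\Lambda_{2r}(z)\subset W\setminus A$. An open path from $A$ to $W^c$ crosses one of the annuli $\Lambda_{2r}(z)\setminus\Lambda_r(z)$. By Lemma~\ref{lem:basic},
\[
\cT(A,W)\le\sum_z\cT(\Lambda_r(z),\Lambda_{2r}(z)).
\]
Thus $-\E\widetilde G(W_*)\le CN\tau(r)$. Comparing with \eqref{eq:gainG} proves (ii). \qed

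\section{Proof ingredients of Theorem~\ref{thm:low}}\label{sec:low}

We prove Proposition~\ref{prop:tune}, with $\k,s,w$ as in \eqref{eq:ksw}.

\subsection{Zero temperature}

Let $P=\{(i,0):0\le i\le N\}$. Put $J_e=1/2$ on the edges of this path, and $J_e=1$ on the other edges with both endpoints in $\Lambda_N$. For $v\in[-1,1]^{\Lambda_N}$ define the convex function
\[
\cE_g(v)=\sum_{e=xy}J_e|v_x-v_y|-\sum_xg_xv_x .
\]
On spin configurations this is, up to a constant, the Hamiltonian with free boundary condition and weakened couplings on $P$. We have $\cE_g(v)=\frac12\int_{-1}^1\cE_g(\mathrm{sgn}(v-y))\,dy$. So almost every level set of a minimizer is a ground state.

\medskip\noindent\textbf{Step 1: block shifts.}
Divide $S=[-N,N]\times[-\k s,(\k+1)s)$ into rows of height $s$, indexed by $-\k\le i\le\k$. Divide each row into blocks of width between $s$ and $2s$. There are at most $CN/\k$ blocks. Let $\eta$ be a small absolute constant. By \eqref{eq:greedy} and independence, with probability at least $e^{-CN/\k}$ we have $|\eps h_A|\le\eta|\partial A|$ for every subset $A$ of every block. Assume this from now on.

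For a block $B$ put $v_B=\sum_{x\in B}v_x$ and
\[
\mathcal N_B(v)=\sum_{x\sim y\in B}|v_x-v_y|+s^{-1}|v_B| .
\]
The discrete Poincar\'e and trace inequalities bound both $s^{-1}\sum_{x\in B}|v_x|$ and the sum of $|v_x|$ over the boundary sites of $B$ by $C\mathcal N_B(v)$. Decomposing $v\1_B$ into level sets then gives
\[
\Big|\sum_{x\in B}\eps h_xv_x\Big|\le C\eta\,\mathcal N_B(v).
\]

Let $v$ minimize $\cE_{\eps h}(v)+s^{-1}\sum_B|v_B|$. Compare it with $(1-\chi)v$, where $\chi=(1-\eta)^{|i|}$ on row $i$ and $\chi=0$ off $S$. The edges inside blocks and the penalty together decrease by at least $\frac12\sum_B\chi_B\mathcal N_B(v)$. The field term and the edges between blocks increase by at most $C\eta\sum_B\chi_B\mathcal N_B(v)$. The edges leaving $S$ increase by at most $CN(1-\eta)^\k$. By minimality, $\sum_B\chi_B\mathcal N_B(v)\le CN(1-\eta)^\k$, and hence
\[
\sum_{x\in P}|v_x|\le CsN(1-\eta)^\k .
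\]

By the optimality conditions, $v$ minimizes $\cE_{\eps h+t}$ for some $t$ that is constant on blocks, vanishes off $S$, and satisfies $|t|\le1/s$. Round $t$ to multiples of $s^{-3}$ and put $g=\eps h+t$. Rounding changes $\cE$ by at most $CN\k^{-3}$, and $|g|\le2$ on $S$. Setting $v$ to zero on $P$, we find
\begin{equation}\label{eq:near}
\min_{v|_P=0}\cE_g(v)\le\min_v\cE_g(v)+N/s .
\end{equation}

\medskip\noindent\textbf{Step 2: exact coexistence.}
Let $v^*$ minimize $\cE_g$ subject to $|v_x|\le1/2$ on $P$. The Lagrange multipliers give a field $u$ supported on $P$ such that $v^*$ minimizes $\cE_{g+u}$ without this constraint, and $u_xv^*_x=-|u_x|/2$. If $v|_P=0$, then
\[
\cE_g(v)=\cE_{g+u}(v)\ge\cE_{g+u}(v^*)=\cE_g(v^*)+\tfrac12\sum_x|u_x| .
\]
So $\sum_x|u_x|\le2N/s$ by \eqref{eq:near}. Also $|u_x|\le6$, since otherwise $v^*_x=\pm1$. The level sets of $v^*$ show that $\cE_{g+u}$ has a ground state with $\sigma|_P\equiv1$ and a ground state with $\sigma|_P\equiv-1$.

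\medskip\noindent\textbf{Step 3: rounding.}
Index the sites of $P$ by $0,\dots,N$. Let $V_i=u_0+\dots+u_i$ and $V'_{-1}=0$. Put $V'_i=V'_{i-1}$ if $|V_i-V'_{i-1}|\le1/4$. Otherwise let $V'_i$ be a multiple of $1/4$ nearest to $V_i$. Let $u'_i=V'_i-V'_{i-1}$.

Between two updates $V$ moves by more than $1/8$, so $\sum|u'_i|\le3\sum|u_i|\le6N/s$. Moreover $u'_i\in\frac14\Z$ and $|u'_i|\le7$. Thus $t+u'$ belongs to a deterministic set $\mathcal S$ with the required size and norm bounds.

Consider the Hamiltonian with the true couplings, free boundary condition, field $g+u'$, and an extra field $\pm1$ at $(N,0)$. By summation by parts it equals, up to a constant,
\[
\cE_{g+u}(\sigma)+\sum_{i<N}\Big(\tfrac12|\sigma_i-\sigma_{i+1}|-(V'_i-V_i)(\sigma_i-\sigma_{i+1})\Big)-(V'_N-V_N\pm1)\sigma_N .
\]
Since $|V'_i-V_i|\le1/4$, the added terms are minimized exactly when $\sigma|_P\equiv\pm1$. By Step 2, every ground state therefore has $\sigma_o=\pm1$. The plus and minus boundary conditions only strengthen the respective extra fields. By monotonicity, $\mathbf m(0,N,\eps h+t+u')=1$. \qed

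\subsection{Contours in a weak field}

From now on $0<T<T_c$, and $m^*>0$ is the spontaneous magnetization. A \emph{contour} of $\sigma$ is a connected component of the set of dual edges that separate opposite spins. Let $\cL_s(\sigma)$ be the total length of the contours of diameter at least $s$.

\begin{lem}\label{lem:contour}
Given $\delta>0$, the following holds if $\eta$, then $c_1$, then $\eps$ are small enough. Let $Q$ be a square of side $\ell\in[s,w]$, and let $u$ be a constant with $|u|\le\eta/\ell$. With probability at least $1-w^{-10}$, we have $|\eps h|\le\eta$ on $Q$, and $\mu=\mu^+_{Q,\eps h+u}$ satisfies
\[
\mu\big(e^{\eta\cL_s}\big)\le2,\qquad \mu(\sigma_x)\ge m^*-\delta\quad\text{for all }x\in Q .
\]
Moreover, for any field with $|g|\le2\eta$ on $\Lambda_{s/4}(x)$, and any boundary condition outside this box, $|\langle\sigma_x\rangle|\le m^*+\delta$.
\end{lem}

\begin{proof}
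The last assertion follows by comparison with the plus and minus boundary conditions on a large fixed box. Let $\mu^0=\mu^+_{Q,0}$.

\medskip\noindent\textbf{Step 1: no disorder.}
In the Edwards--Sokal coupling, contours consist of dual-open edges. The dual model is subcritical, so its connection probabilities decay exponentially, uniformly in the boundary condition \cite{ABF,DT}. Mark $z$ if a dual-open path crosses $\Lambda_{2L}(Lz)\setminus\Lambda_L(Lz)$. For a large constant $L$, this marking is $q$-sparse with $q$ as small as we wish.

The boxes $\Lambda_L(Lz)$ met by a contour $\gamma$ of large diameter form a marked animal. Its size $n$ is at least $\mathrm{diam}(\gamma)/(10L)$, and all the contours together have length at most $CL^2n$ in these boxes. Take $\eta_0=1/(CL^2)$. Summing over unions of such animals gives
\begin{equation}\label{eq:pure1}
\mu^0\big(e^{\eta_0\cL_s}\big)\le\exp\Big(C|Q|\sum_{n\ge s/(10L)}(Cq^{1/100})^n\Big)\le2 .
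\end{equation}
Summing over single animals gives, for a large constant $R$ and every $x$,
\begin{equation}\label{eq:pure2}
\sum_\gamma e^{\eta_0|\gamma|}\,\mu^0(\gamma\text{ is a contour})\le\delta/4 .
\end{equation}
Here $\gamma$ ranges over the contours of diameter at least $R$ that surround a site of $\Lambda_{10R}(x)$.

\medskip\noindent\textbf{Step 2: flipping the field.}
This step follows \cite{DZ}. Let $h^A$ be $h$ with its signs reversed on $A\subset Q$, and put
\[
X_A=T\log\big(\cZ^+_{Q,\eps h^A+u}\big/\cZ^+_{Q,\eps h+u}\big).
\]
Given the field off the symmetric difference $A\triangle A'$, the increment $X_A-X_{A'}$ is an odd function of the remaining field. It is $2\eps|A\triangle A'|^{1/2}$-Lipschitz, so it is subgaussian at that scale.

Talagrand's comparison theorem \cite[Chapter 2]{Tal} states that for such a process and any family $\mathcal F$ containing $\emptyset$,
\[
\max_{\mathcal F}X_A\le C\eps\Big(\E\max_{\mathcal F}h_A+y\max_{\mathcal F}|A|^{1/2}\Big)\quad\text{with probability at least }1-Ce^{-y^2}.
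\]
Apply this to $\mathcal F=\{A:|\partial A|\le n\}$ for each $n\le4w^2$, with $y=c\eta/\eps$. Use \eqref{eq:greedy} and $|A|^{1/2}\le|\partial A|$. For small $c_1$, with probability at least $1-w^{-10}$, we obtain
\[
X_A\le\eta|\partial A|\quad\text{for all }A\subset Q,\qquad |\eps h|\le\eta\quad\text{on }Q .
\]

\medskip\noindent\textbf{Step 3: comparison of contour weights.}
We claim that for every field with $|g|\le2\eta$ and every finite set $\Delta$,
\begin{equation}\label{eq:pin}
\mu^+_{Q,g}(\sigma|_\Delta\equiv1)\le e^{\eta_0|\Delta|/50}\mu^0(\sigma|_\Delta\equiv1).
\end{equation}
Pin the sites of $\Delta$ one at a time, and let $x$ be the current site. Its conditional probability of being plus increases if we also pin everything outside $\Lambda_{R'}(x)$. For fixed $R'$ and small $\eta$, removing $g$ then changes this probability by at most $\eta_0/200$. At zero field, the GHS inequality \cite{GHS} says that $\langle\sigma_x\rangle$ has nonpositive mixed second derivatives in nonnegative fields. So the effect of the extra pinning is largest when nothing else is pinned, and it is at most $\langle\sigma_o\rangle^+_{\Lambda_{R'},0}-m^*$. This is at most $\eta_0/200$ for large $R'$. The conditional probabilities under $\mu^0$ are at least $1/2$, so \eqref{eq:pin} follows.

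For a family $\Gamma$ of disjoint contours, of total length $|\Gamma|$, let $\sigma^\Gamma$ be the configuration with exactly these contours. Let $A=\{\sigma^\Gamma=-1\}$. Let $\Delta$ be the set of corners of the faces visited by $\Gamma$, and let $\cA_\Gamma=\{\sigma=\sigma^\Gamma\text{ on }\Delta\}$. Then $|\partial A|=|\Gamma|$, $|A|\le\ell|\Gamma|$ and $|\Delta|\le4|\Gamma|$. Flipping the spins and $h$ on $A$ gives
\[
\mu(\cA_\Gamma)\le e^{-2\beta|\Gamma|+2\beta|u||A|+\beta X_A}\,\mu^+_{Q,\eps h^A+u}(\sigma|_\Delta\equiv1),\qquad \mu^0(\cA_\Gamma)=e^{-2\beta|\Gamma|}\mu^0(\sigma|_\Delta\equiv1).
\]
By Step 2 and \eqref{eq:pin},
\begin{equation}\label{eq:comp}
\mu(\cA_\Gamma)\le e^{\eta_0|\Gamma|/4}\mu^0(\cA_\Gamma).
\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
On $\cA_\Gamma$, every member of $\Gamma$ is a contour. Conversely, $\sigma\in\cA_\Gamma$ whenever $\Gamma$ is a family of contours of $\sigma$, none of which is surrounded by a contour outside $\Gamma$.

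This applies to the family of all contours of diameter at least $s$. So for $\eta\le\eta_0/4$, \eqref{eq:comp} and \eqref{eq:pure1} give
\[
\mu\big(e^{\eta\cL_s}\big)\le\mu^0\Big(\prod_{\mathrm{diam}\,\gamma\ge s}\big(1+e^{\eta_0|\gamma|/2}\big)\Big)\le\mu^0\big(e^{\eta_0\cL_s}\big)\le2 .
\]
It also applies to a single outermost contour. If there is no plus circuit around $x$ in $\Lambda_{10R}(x)$, then one of the contours in \eqref{eq:pure2} occurs as an outermost contour. This has $\mu$-probability at most $\delta/4$. Conditioning on the outermost plus circuit gives $\mu(\sigma_x)\ge m^*-\delta$ for small $\eta$.
\end{proof}

\subsection{Positive temperature}

Fix $\delta$ small compared with $(m^*)^2$, and take $\eta$ from Lemma~\ref{lem:contour}. Divide $S=[0,N]\times[0,w)$ into squares $Q_i$ of side $w$, and divide these into blocks of side $s$. There are $\k$ rows of blocks, and at most $CN/\k$ blocks in all. For a block $B$, let $B'$ and $B''$ be the concentric squares of sides $3s$ and $7s$. Call $B$ \emph{interior} if $B''$ lies in some $Q_i$. Put $b=\eta/(7s)$.

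Assume that the conclusions of Lemma~\ref{lem:contour}, and their analogues for the minus boundary condition, hold for every $Q_i$ with $u=0$, and for $B''$ with $u=\pm b$ whenever $B$ is interior. The conditions for different $Q_i$ are independent, so this has probability at least $e^{-CN/w}$.

\medskip\noindent\textbf{Step 1: block shifts.}
For $t$ constant on blocks and zero off $S$, let $\mu_t=\mu^+_{\Lambda_N,\eps h+t}$. Let $\pi^\pm$ be the product of the measures $\mu^\pm_{Q_i,\eps h}$ and $\mu^+_{\Lambda_N\setminus S,\eps h}$. The Hamiltonians differ on $O(N)$ edges, so $e^{-CN}\le\mu_0/\pi^\pm\le e^{CN}$. Put
\[
M_B=\sum_{x\in B}\sigma_x,\qquad a_B=\tfrac12\big(\pi^+(M_B)+\pi^-(M_B)\big),\qquad \Psi(t)=\log\mu_0\Big(e^{\beta\sum_Bt_B(M_B-a_B)}\Big).
\]
Lemma~\ref{lem:contour} gives $|a_B|\le\delta s^2$ for interior $B$. Applying Jensen's inequality under $\pi^+$ and under $\pi^-$, and averaging, we get $\Psi(t)\ge-CN$ for all $t$.

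Let $t$ minimize $\Psi$ subject to $|t_B|\le b$. Then $t_B(\mu_t(M_B)-a_B)=-b|\mu_t(M_B)-a_B|$ for each $B$. Writing $\mathrm{Ent}$ for relative entropy, we obtain
\begin{equation}\label{eq:ent}
\mathrm{Ent}(\mu_t\,|\,\mu_0)+\beta b\sum_B|\mu_t(M_B)-a_B|=-\Psi(t)\le CN .
\end{equation}
Let $\cL=\sum_i\cL_s(\sigma|_{Q_i})$, where each restriction is extended by plus spins. The entropy inequality gives
\begin{equation}\label{eq:L}
\eta\,\mu_t(\cL)\le\mathrm{Ent}(\mu_t\,|\,\pi^+)+\log\pi^+(e^{\eta\cL})\le CN .
\end{equation}

Call $B$ \emph{good} if it is interior, $|\mu_t(M_B)|\le2\delta s^2$, and with $\mu_t$-probability at least $1-\delta$ no contour counted in $\cL$ for its square $Q_i$ meets $B''$. A contour of length $l\ge s$ meets at most $Cl/s$ of the squares $B''$. By \eqref{eq:ent} and \eqref{eq:L}, at most $CN/s$ blocks are not good. Hence some row contains at most $CN/(s\k)$ blocks that are not good.

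\medskip\noindent\textbf{Step 2: good blocks carry both phases.}
Let $B$ be good, and let $y$ be a central site of the next block in its row. Let $E^\pm$ be the event that a circuit of $\pm$ spins in $B''\setminus B'$ surrounds $B'$. If no contour of diameter at least $s$ meets $B''$, then exactly one of $E^+$ and $E^-$ occurs. Put $\phi=\1_{E^+}-\1_{E^-}$.

For $x\in B\cup\{y\}$, let $X_x$ be the conditional $\mu_t$-mean of $\sigma_x$ given the spins outside $B'$. By Lemma~\ref{lem:contour}, $|X_x|\le m^*+\delta$. Condition on the outermost plus circuit and compare with $\mu^+_{B'',\eps h-b}$. This gives $\mu_t(X_x\1_{E^+})\ge(m^*-\delta)\mu_t(E^+)$, and the symmetric bound holds on $E^-$. Therefore
\[
\mu_t\big(|X_x-m^*\phi|\big)\le10\delta .
\]
Averaging over $x\in B$ gives $|m^*\mu_t(\phi)|\le12\delta$. By the FKG inequality for the conditional measure, and the choice of $\delta$,
\[
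\mathrm{Cov}_{\mu_t}(\sigma_x,\sigma_y)\ge\mathrm{Cov}_{\mu_t}(X_x,X_y)\ge(m^*)^2/2\qquad(x\in B).
\]

\medskip\noindent\textbf{Step 3: a long disagreement path.}
Consider $\bP_{\Lambda_N}$ with the field $\eps h+t$, and the row chosen in Step 1. By Lemma~\ref{lem:basic}(iv), the centre of a good block is connected to the centre of the next block with probability at least $(m^*)^2/8$.

The field is bounded on $S$. So each edge in $\Lambda_N$ with endpoints in $S\cup\Lambda_N^c$ is open with probability at least $c$. We use straight paths to pass the blocks that are not good, to reach the row from $o$, and to leave $\Lambda_N$. By FKG,
\[
\mathbf m(T,N,\eps h+t)=\bP_{\Lambda_N}(o\lr\Lambda_N^c)\ge\exp\Big(-C\Big(\frac Ns+s\cdot\frac N{s\k}+w\Big)\Big)\ge e^{-CN/\k}.
\]

Finally, round each $t_B$ towards zero to a multiple of $s^{-3}$. This changes the last probability by a factor of at most $e^{C|S|s^{-3}}\le e^{CN/\k}$. The rounded fields form a deterministic set $\mathcal S$ with $\log|\mathcal S|\le C(N/\k)\log\k$, and they satisfy $\sum_xt_x^2\le|S|b^2\le CN/\k$. This completes the proof of Proposition~\ref{prop:tune}. \qed

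\begin{thebibliography}{99}\small
\bibitem{ABF} M. Aizenman, D. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).
\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
\bibitem{AHP} M. Aizenman, M. Harel and R. Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180 (2020).
\bibitem{AP} M. Aizenman and R. Peled. A power-law upper bound on the correlations in the 2D random field Ising model. \emph{Comm. Math. Phys.} 372 (2019).
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{BN} Y. Bar-Nir. Upper and lower bounds for the correlation length of the two-dimensional random-field Ising model. arXiv:2205.01522.
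\bibitem{Cha} S. Chatterjee. On the decay of correlations in the random field Ising model. \emph{Comm. Math. Phys.} (2018); arXiv:1709.04151.
\bibitem{COP} X. Cheng, F. Otto and M. Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.
\bibitem{DHX} J. Ding, F. Huang and A. Xia. A phase transition and critical phenomenon for the two-dimensional random field Ising model. \emph{J. Eur. Math. Soc.}, doi:10.4171/jems/1793; arXiv:2310.12141.
\bibitem{DLX} J. Ding, Y. Liu and A. Xia. Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. \emph{Invent. Math.} (2024).
\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} (2023).
\bibitem{DW} J. Ding and M. Wirth. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. \emph{Duke Math. J.} (2023); arXiv:2011.08768.
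\bibitem{DX} J. Ding and J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} (2021); arXiv:1905.05651.
\bibitem{DZ} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} (2024); arXiv:2110.04531.
\bibitem{DT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{GHS} R. Griffiths, C. Hurst and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11 (1970).
\bibitem{IM} Y. Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35 (1975).
\bibitem{LS} T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9 (1989).
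\bibitem{OPW} F. Otto, M. Palmieri and C. Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.
\bibitem{RW} T. Ried and C. Wagner. Large scale regularity and correlation length for almost length-minimizing random curves in the plane. arXiv:2412.17625.
\bibitem{Ros} H. Rosenthal. On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables. \emph{Israel J. Math.} 8 (1970).
\bibitem{SS} Z.-Y. Su and X. Sun. The rounding length of the planar random-bond Potts model. arXiv:2612.07742.
\bibitem{Tal} M. Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.
\end{thebibliography}

\end{document}
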